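\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\flow}{\mathcal{P}}
\newcommand{\wflow}{\widehat{\mathcal{P}}}
\newcommand{\core}{\operatorname{core}}

\title{Flow-augmentation with optimal success probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Flow-augmentation adds random edges to a graph so that an unknown minimal $(s,t)$-cut of size at most $k$ becomes a minimum cut. Kim, Kratsch, Pilipczuk, and Wahlstr\"om achieved success probability $2^{-\Oh(k\log k)}$ in undirected graphs and $2^{-\Oh(k^4\log k)}$ in directed graphs.

We show that the optimal probability in undirected graphs is $2^{-\Theta(k)}$. More precisely, if $\lambda\geq1$ is the maximum $(s,t)$-flow value, then it is $\binom{2k-\lambda}{k-\lambda}^{-\Theta(1)}$, and it is attained in time $\Oh(k(n+m))$. We also give a deterministic version. For directed graphs we obtain probability $k^{-\Oh(k-\lambda)}\geq 2^{-\Oh(k\log k)}$, again in time linear in the graph size.

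As a consequence, undirected \textsc{Bi-objective $(s,t)$-Cut} can be solved in randomized time $2^{\Oh(k)}(n+m)$.
\end{abstract}

\section{Introduction}

Many graph separation problems become easy once the solution is known to be a \emph{minimum} cut. Flow-augmentation, due to Kim, Kratsch, Pilipczuk, and Wahlstr\"om~\cite{I,II}, is a randomized reduction to this case. It has settled the parameterized complexity of weighted cut problems, of \textsc{Chain SAT}, and of Boolean \textsc{MinCSP}~\cite{I,III}.

The reduction has to be repeated until it succeeds, so its success probability enters the running time of every application. For cuts of size $k$, the best bounds we know of are $2^{-\Oh(k\log k)}$ for undirected graphs~\cite{II} and $2^{-\Oh(k^4\log k)}$ for directed graphs~\cite{I}. The recent rooted variant of Anand, Saranurak, and Wang~\cite{ASW} still relies on the latter. In this paper we determine the right bound for undirected graphs, and we extend the previous undirected bound to directed graphs.

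Let $G=(V,E)$ be an undirected multigraph with $n$ vertices and $m$ edges. Let $s,t\in V$ be distinct, and let $\lambda$ be the maximum number of edge-disjoint $(s,t)$-paths. For an $(s,t)$-cut $Z\subseteq E$, let $R_s$ and $R_t$ be the components of $G-Z$ that contain $s$ and $t$. Let $Z_{s,t}\subseteq Z$ be the set of edges between $R_s$ and $R_t$. We say that a pair $(A,\wflow)$ \emph{captures} $Z$ if
\begin{itemize}
\item $A$ is a multiset of new parallel copies of edges of $E\setminus Z$, and
\item $\wflow$ consists of $|Z_{s,t}|$ edge-disjoint $(s,t)$-paths in $G+A$, each containing exactly one edge of $Z$.
\end{itemize}
Suppose that $Z_{s,t}$ is itself a cut, as it is for minimal cuts and for the \emph{eligible} cuts of~\cite{II}. Then capturing $Z$ makes $Z_{s,t}$ a minimum cut of $G+A$, and $\wflow$ is a witnessing flow in the sense of~\cite{II}.

\begin{theorem}\label{thm:main}
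There is a randomized algorithm that, given an undirected multigraph $G$, vertices $s,t$, and a positive integer $k\geq\lambda$, runs in time $\Oh(k(n+m))$ and outputs a pair $(A,\wflow)$ such that every $(s,t)$-cut of size at most $k$ is captured with probability at least
\[
\binom{2k-\lambda}{k-\lambda}^{-\Oh(1)}\ \geq\ 2^{-\Oh(k)} .
\]
\end{theorem}

We compare this with Theorem~1.1 of~\cite{II}.
\begin{itemize}
\item The exponent drops from $k\log k$ to $k$, and further to $d\log(2k/d)$, where $d=k-\lambda$. For constant $d$ the probability is inverse polynomial in $k$.
\item The running time is that of $k$ Ford--Fulkerson iterations.
\item The cut need not be eligible, and $A$ only duplicates existing edges. In particular, planarity and treewidth are preserved.
\item The value $\lambda^\ast=|Z_{s,t}|$ is not part of the input. To obtain the output format of~\cite{II}, return $\lambda^\ast$ parallel $st$-edges whenever $|\wflow|\neq\lambda^\ast$.
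\end{itemize}

The probability is optimal for every $\lambda\geq1$, up to the constant in the exponent. This remains true if $A$ may contain arbitrary vertex pairs and the running time is unlimited.

\begin{theorem}\label{thm:lower}
For all $1\leq\lambda\leq k$ there is a graph $G$ with maximum flow value $\lambda$ that has
$\frac{\lambda}{2k-\lambda}\binom{2k-\lambda}{k-\lambda}$
minimal $(s,t)$-cuts of size $k$ such that, for every multiset $A$ of vertex pairs, at most one of them is a minimum $(s,t)$-cut of $G+A$.
\end{theorem}

It was left open in~\cite{II} whether the undirected algorithm can be derandomized without loss in the dependence on $k$. Ours can.

\begin{theorem}\label{thm:det}
In the setting of Theorem~\ref{thm:main}, one can deterministically compute in time $2^{\Oh(k)}(n+m)^{1+o(1)}$ a list of $\binom{2k-\lambda}{k-\lambda}^{\Oh(1)}m^{o(1)}$ pairs such that every $(s,t)$-cut of size at most $k$ is captured by one of them.
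\end{theorem}

A separate argument handles directed graphs. The full statement, Theorem~\ref{thm:dir}, also covers the star cuts and witnessing flows of~\cite{I}.

\begin{theorem}\label{thm:dir-intro}
Given a directed graph $G$, vertices $s,t$, and a positive integer $k\geq\lambda$, one can sample in time $k^{\Oh(1)}(n+m)$ a set $A$ of infinite-capacity arcs such that every minimal $(s,t)$-cut of size at most $k$ is a minimum $(s,t)$-cut of $G+A$ with probability $k^{-\Oh(k-\lambda)}\geq2^{-\Oh(k\log k)}$.
\end{theorem}

The exponent here is optimal when $k-\lambda\leq k^{1-\varepsilon}$ for a fixed $\varepsilon>0$. In general it may be too large by a factor of $\log k$: we do not know whether $2^{-\Oh(k)}$ is attainable in directed graphs.

In \textsc{Bi-objective $(s,t)$-Cut} the edges have positive weights, and we seek an $(s,t)$-cut with at most $k$ edges and weight at most $W$. The previous running times had parametric factors $2^{\Oh(k\log k)}$ in undirected graphs~\cite{II} and $2^{\Oh(k^4\log k)}$ in directed graphs~\cite{I}.

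\begin{corollary}\label{cor:bi}
In undirected graphs, \textsc{Bi-objective $(s,t)$-Cut} can be solved in randomized time $2^{\Oh(k)}(n+m)$ and in deterministic time $2^{\Oh(k)}(n+m)^{1+o(1)}$. In directed graphs, it can be solved in randomized time $2^{\Oh(k\log k)}(n+m)^{\Oh(1)}$.
\end{corollary}

\paragraph{Techniques and earlier work.}
We do not use the decomposition into blocks and bundles of~\cite{II}. Instead we sample the witnessing flow directly, as an integer circulation with the right values on $Z$. A random even subgraph guesses the lowest bit of these values. After subtracting it and dividing by two, a constant fraction of $Z$ has value zero and lies outside a spanning tree. We delete non-tree edges at random and recurse on a smaller set $Z$.

Several ingredients are classical. The choice among three spanning trees comes from Jaeger's 8-flow theorem~\cite{Jae}. Pritchard and Thurimella~\cite{PT} used random even subgraphs to detect small cuts. The random deletion is a form of color-coding~\cite{AYZ}, and the recursion on a sample resembles that of Karger, Klein, and Tarjan~\cite{KKT}. The graph in Theorem~\ref{thm:lower} is a variant of the standard tight example for important separators (see~\cite{book}). Our directed proof takes two ideas from~\cite{I}: tracking residual reachability along flow paths, and chaining residual paths by new arcs.

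\section{Preliminaries}

Graphs may have parallel edges and loops. We write $\delta(X)$ for the set of edges with exactly one endpoint in $X$. A graph with a single vertex counts as $3$-edge-connected.

Fix an arbitrary orientation of every edge, and let $\Gamma\in\{\ZZ,\ZZ_2\}$. A \emph{circulation} is a map $E\to\Gamma$ with equal inflow and outflow at every vertex. The supports of $\ZZ_2$-circulations are the \emph{even subgraphs}. Given a spanning tree, every set of non-tree edges is the non-tree part of exactly one even subgraph. Orienting an even subgraph along Euler tours turns it into an integer circulation with values $\pm1$ on its edges and $0$ elsewhere. Both constructions take linear time.

A \emph{pattern} is a map $p\colon Z\to\Gamma$ with $Z\subseteq E$, and its \emph{size} is $|Z|$. A circulation \emph{matches} $p$ if it equals $p$ on $Z$. The pattern is \emph{feasible} in $G$ if some circulation matches it.

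\begin{proposition}\label{prop:feasible}
A pattern $p\colon Z\to\Gamma$ is feasible if and only if its net outflow from every component of $G-Z$ is zero.
\end{proposition}
\begin{proof}
For necessity, sum the conservation law over a component. For sufficiency, root a spanning tree in each component of $G-Z$ and give the other edges of $G-Z$ value $0$. Working from the leaves up, choose the value of each parent edge so as to balance its child. The condition says that the root is then balanced too.
\end{proof}

\begin{proposition}\label{prop:reduce}
Given a connected graph $G$, one can find in linear time a forest $X\subseteq E$ such that $G^\ast=G/X$ is $3$-edge-connected and the following holds.
\begin{enumerate}
\item Every circulation of $G^\ast$ extends uniquely, and in linear time, to a circulation of $G$, called its \emph{lift}.
\item For every feasible pattern $p$ in $G$ there is a feasible pattern $p^\ast$ in $G^\ast$, of no larger size, such that the lift of any circulation matching $p^\ast$ matches $p$. Every value of $p^\ast$ is, up to sign, a value of $p$.
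\end{enumerate}
\end{proposition}
\begin{proof}
Call two non-bridge edges equivalent if they lie on exactly the same cycles. Two distinct such edges are equivalent precisely when they form a $2$-edge cut. The nontrivial classes are the cycles of the cactus of $2$-edge cuts, which can be computed in linear time together with the bridges~\cite{MNS,Tsin}.

Choose a representative in each class, and let $X$ consist of all other edges, including the bridges. Every cycle is a union of classes and so contains a representative. Hence $X$ is a forest. The edge cuts of $G/X$ are the edge cuts of $G$ that avoid $X$, so none has size $1$ or $2$.

The first item follows from Proposition~\ref{prop:feasible} with $Z=E\setminus X$. For the second, note that all circulations vanish on bridges, and their values on equivalent edges agree up to a fixed sign. Take a circulation matching $p$, and let $p^\ast$ be its restriction to the representatives of the classes that meet the domain of $p$.
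\end{proof}

\begin{proposition}\label{prop:trees}
In a $3$-edge-connected graph one can find in linear time three spanning trees such that no edge belongs to all three.
\end{proposition}
\begin{proof}
Doubling every edge gives a $6$-edge-connected graph, which has three disjoint spanning trees by the theorem of Nash-Williams and Tutte. This is the existence proof of~\cite{Jae}.

For the running time we use a result of Schlipf and Schmidt~\cite{SS}. Given a $3$-edge-connected graph and a root $r$, they compute in linear time three spanning trees such that, for every vertex $v$, the three tree paths from $v$ to $r$ are pairwise edge-disjoint.\footnote{The case of simple graphs suffices. Drop the loops, and replace each vertex by a wheel with one rim vertex per incident edge. The result is simple and $3$-edge-connected, and its spanning trees contract to connected spanning subgraphs of the original graph.} If an edge $e$ were in all three trees, then two of them would direct it towards $r$ in the same way. Two of the paths from one endpoint of $e$ would then both begin with $e$.
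\end{proof}

\section{Undirected flow-augmentation}

A \emph{unit pattern} is an integer pattern with values in $\{-1,0,1\}$. The core of the proof is the following statement, which does not mention cuts.

\begin{theorem}\label{thm:sample}
Given a graph $G$ and an integer $k\geq1$, one can sample in time $\Oh((n+m)\log(k+1))$ an integer circulation that matches any fixed feasible unit pattern of size at most $k$ with probability at least $2^{-12k-\Oh(\log(k+1))}$.
\end{theorem}

\subsection{Sampling a circulation}

Identifying one vertex from each component does not change the circulations, so we assume that $G$ is connected. The algorithm is shown in Figure~\ref{fig:sample}. Its recursive calls are again on connected graphs.

\begin{figure}[ht]
\small
\noindent\textbf{Algorithm} \textsc{Circulation}$(G,k)$
\begin{enumerate}
\item If $k=0$, return the zero circulation.
\item\label{st:tree} Compute $G^\ast$ by Proposition~\ref{prop:reduce}. Choose $T$ uniformly among the three spanning trees of $G^\ast$ given by Proposition~\ref{prop:trees}.
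\item\label{st:even} Choose a uniformly random even subgraph $C$ of $G^\ast$, and orient it to a circulation $\gamma_0$.
\item\label{st:sign} Choose $\gamma\in\{\gamma_0,-\gamma_0\}$ by a fair coin.
\item\label{st:delete} Obtain $F$ from $G^\ast$ by deleting each edge outside $T$ independently with probability $1/2$.
\item Let $\phi'=\textsc{Circulation}(F,\lfloor5k/6\rfloor)$, extended by zero to the deleted edges.
\item Return the lift of $\gamma+2\phi'$.
\end{enumerate}
\caption{The circulation sampler.}\label{fig:sample}
\end{figure}

The deletion step may remove any number of edges outside the pattern. The next lemma shows that only a few of these edges matter.

\begin{lemma}\label{lem:delete}
Let $T$ be a spanning tree of a graph $G$, let $p\colon Z\to\Gamma$ be feasible in $G$, and suppose that $p$ vanishes on $D\subseteq Z\setminus T$. Then there is a set $L$ of at most $|Z\cap T|$ edges outside $T\cup Z$ with the following property. The restriction of $p$ to $Z\setminus D$ is feasible in every subgraph $F$ of $G$ that contains $T\cup L\cup(Z\setminus D)$ and avoids $D$.
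\end{lemma}
\begin{proof}
The forest $T-Z$ has $|Z\cap T|+1$ components, each contained in a component of $G-Z$. Add edges of $G-Z$ one at a time, each merging two components, until the components are those of $G-Z$. Let $L$ be the set of added edges.

For $F$ as in the statement, $F-Z$ has the same components as $G-Z$. Since $p$ vanishes on $D$, dropping $D$ does not change its net outflow from any of them. Now apply Proposition~\ref{prop:feasible}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Let $\pi(k)$ be the infimum of the success probability over all connected graphs and all feasible unit patterns of size at most $k$. Clearly $\pi(0)=1$. We show that for $k\geq1$,
\begin{equation}\label{eq:rec}
\pi(k)\ \geq\ \tfrac16\cdot4^{-k}\cdot\pi(\lfloor5k/6\rfloor).
\end{equation}
By Proposition~\ref{prop:reduce}, it suffices that $\gamma+2\phi'$ match a given feasible unit pattern $p\colon Z\to\ZZ$ in $G^\ast$ with $|Z|\leq k$. We go through the random steps, each time conditioning on the success of the earlier ones.

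\emph{Step~\ref{st:tree}.} Every edge of $Z$ is missed by at least one of the three trees. So $|Z\setminus T|\geq|Z|/3$ with probability at least $1/3$.

\emph{Step~\ref{st:even}.} Restriction to $Z$ is a linear map from the $\ZZ_2$-circulations to $\ZZ_2^Z$. Its image contains $p\bmod2$, since $p$ is feasible. Hence, with probability at least $2^{-k}$, the set $C\cap Z$ is exactly the support of $p$. In that case, for either sign of $\gamma$, the pattern
\[
p'=\tfrac12\,(p-\gamma|_Z)
\]
satisfies $p'(e)\in\{0,p(e)\}$ for all $e\in Z$, so it is a unit pattern. Both $p$ and $\gamma|_Z$ satisfy the condition of Proposition~\ref{prop:feasible}. Therefore $p'$ does too, and it is feasible in $G^\ast$.

\emph{Step~\ref{st:sign}.} Every $e\in Z$ has $p'(e)=0$ for at least one of the two signs. Thus, with probability at least $1/2$, the set $D=\{e\in Z\setminus T:p'(e)=0\}$ contains at least half of $Z\setminus T$. Then $|Z\setminus D|\leq5|Z|/6\leq 5k/6$.

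\emph{Step~\ref{st:delete}.} Apply Lemma~\ref{lem:delete} to $p'$ and $D$. Its requirements on $F$ prescribe the outcomes of $|L|+|Z\setminus T|\leq|Z|$ coins, so they hold with probability at least $2^{-k}$.

The restriction of $p'$ to $Z\setminus D$ is now a feasible unit pattern in $F$. So $\phi'$ matches it with probability at least $\pi(\lfloor5k/6\rfloor)$. Both $\phi'$ and $p'$ vanish on $D$. Hence $\gamma+2\phi'=\gamma+2p'=p$ on all of $Z$, which proves~\eqref{eq:rec}.

The recursion has $\Oh(\log(k+1))$ levels, and their parameters sum to at most $6k$. This gives the probability bound. Every level takes linear time, and all values are bounded by $k^{\Oh(1)}$.
\end{proof}

\subsection{From circulations to flow-augmentation}

\begin{lemma}\label{lem:basic}
Given $G,s,t$ and $k\geq1$, one can sample in time $\Oh(k(n+m))$ a pair that captures any fixed $(s,t)$-cut of size at most $k$ with probability $2^{-\Oh(k)}$.
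\end{lemma}
\begin{proof}
Add a new edge from $t$ to $s$, and sample a circulation $\phi$ by Theorem~\ref{thm:sample}. Its restriction to $G$ is an integer $(s,t)$-flow of some value $\nu$. If $\nu\notin[0,k]$, return $(\emptyset,\emptyset)$. Otherwise extract $\nu$ paths from $s$ to $t$ that use each edge $e$ at most $|\phi(e)|$ times, and only in the direction of the flow. For every edge that is used $j\geq2$ times, put $j-1$ copies into $A$. The paths are then edge-disjoint in $G+A$, and they form $\wflow$.

Let $Z$ be an $(s,t)$-cut of size at most $k$. Let $p$ be the pattern that sends one unit from $R_s$ to $R_t$ along each edge of $Z_{s,t}$ and is zero on the rest of $Z$. Each $e\in Z_{s,t}$ lies on a cycle made of $e$, a path in $R_t$, the new edge, and a path in $R_s$, where both paths avoid $Z$. The sum of these cycles matches $p$, so $p$ is feasible.

Suppose that $\phi$ matches $p$, which happens with probability $2^{-\Oh(k)}$. Since $\delta(R_s)\subseteq Z$ in $G$, we have $\nu=|Z_{s,t}|$. The only edges of $Z$ that carry flow are directed from $R_s$ to $R_t$, and no flow leaves $R_t$ in $G$. Hence every extracted path contains exactly one edge of $Z$. No edge of $Z$ carries more than one unit, so none is copied.
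\end{proof}

This already gives the bound $2^{-\Oh(k)}$. To obtain the dependence on $\lambda$, we show that most paths of a maximum flow can be kept as they are.

\begin{lemma}\label{lem:above}
Let $\flow$ be a family of $\lambda$ edge-disjoint $(s,t)$-paths, and let $Z$ be an $(s,t)$-cut with $|Z|\leq\lambda+d$. There is a subfamily $\mathcal I\subseteq\flow$ with $|\mathcal I|\leq5d$ such that the following holds for $\mathcal Q=\flow\setminus\mathcal I$, $G'=G-E(\mathcal Q)$, and $Z'=Z\cap E(G')$.
\begin{enumerate}
\item $Z'$ is an $(s,t)$-cut of $G'$ of size at most $6d$.
\item If $(A,\wflow)$ captures $Z'$ in $G'$, then $(A,\wflow\cup\mathcal Q)$ captures $Z$ in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a path of $\flow$ \emph{clean} if it contains exactly one edge of $Z$. That edge then lies in $Z_{s,t}$. Every other path of $\flow$ contains at least two edges of $Z$, so at most $d$ paths are not clean. Consequently, at most $2d$ edges of $Z$ lie on no clean path.

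For each such edge $e$ that belongs to $Z_{s,t}$, follow a path of $G-Z$ from its endpoint in $R_s$ to $s$. If this path visits a vertex of a clean path, let $v$ be the first such vertex, and \emph{mark} one clean path through $v$. As $v\in R_s$, the part of the marked path between $s$ and $v$ avoids $Z$. Do the same for the endpoint of $e$ in $R_t$. At most $4d$ paths are marked in total.

Let $\mathcal I$ consist of the marked paths and the paths that are not clean. Then $|\mathcal I|\leq5d$ and $|Z'|\leq2d+4d$, and $Z'$ is clearly a cut of $G'$.

Every edge of $Z_{s,t}\cap E(G')$ still has its endpoints connected to $s$ and $t$ in $G'-Z'$. For an edge on a marked path, that path provides the connections, and for the other edges the marking does. Hence the set $Z'_{s,t}$, computed in $G'$, equals $Z_{s,t}\cap E(G')$. Each path of $\mathcal Q$ is clean and supplies one of the remaining edges of $Z_{s,t}$. The second item follows.
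\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute a maximum flow $\flow$, and put $d=k-\lambda$. If $d=0$, then $(\emptyset,\flow)$ captures every cut of size at most $k$.

Otherwise, select each path of $\flow$ independently with probability $\rho=d/(2k)$, and let $\mathcal Q$ be the family of unselected paths. Apply Lemma~\ref{lem:basic} to $G-E(\mathcal Q)$ with parameter $6d$, and add $\mathcal Q$ to the returned paths. This takes time $\Oh(k(n+m))$.

The selected family is the family $\mathcal I$ of Lemma~\ref{lem:above} with probability at least $\rho^{5d}(1-\rho)^k\geq\rho^{5d}e^{-d}$. So the success probability is at least
\[
(d/2k)^{5d}\,2^{-\Oh(d)}\ =\ (2k/d)^{-\Oh(d)}.
\]
Finally, $(2k/d)^{d/2}\leq(1+k/d)^d\leq\binom{k+d}{d}\leq4^k$, and $k+d=2k-\lambda$.
\end{proof}

\subsection{Derandomization}

Put $\ell=\log(m+2)$. A family of subsets of a ground set is \emph{$k$-universal} if its traces on every set of at most $k$ elements include all subsets of that set. For a ground set of at most $m$ elements, a $k$-universal family of size $2^{\Oh(k)}\ell$ can be constructed in time $2^{\Oh(k)}m\ell$~\cite{NSS}.

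Such a family replaces the coins in Step~\ref{st:delete}. It does not directly replace Step~\ref{st:even}, because the value of a tree edge may depend on many coins. For that step we use the same recursion over $\ZZ_2$.

\begin{lemma}\label{lem:mod2}
Given a connected graph and $k$, one can list $2^{\Oh(k)}\ell^{\Oh(\log(k+1))}$ circulations over $\ZZ_2$, in time $\Oh((n+m)\log(k+2))$ times this bound, such that every feasible $\ZZ_2$-pattern of size at most $k$ is matched by one of them.
\end{lemma}
\begin{proof}
For $k=0$, list the zero circulation. Otherwise pass to $G^\ast$. Try each of the three trees $T$, and each pair $Y,Y'$ of members of a $k$-universal family on the non-tree edges. Let $\gamma$ be the even subgraph with non-tree part $Y$, and let $F=T\cup Y'$. For every $\phi'$ listed recursively for $(F,\lfloor2k/3\rfloor)$, list the lift of $\gamma+\phi'$. The bounds on size and time follow because the parameter decreases geometrically.

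Let $p\colon Z\to\ZZ_2$ be feasible in $G^\ast$ with $|Z|\leq k$. Some $T$ has $|Z\cap T|\leq2k/3$. For some $Y$, the feasible pattern $p-\gamma|_Z$ vanishes on $D=Z\setminus T$. For some $Y'$, the graph $F$ meets the requirements of Lemma~\ref{lem:delete}. By induction, some $\phi'$ matches $p-\gamma|_Z$ on $Z\cap T$. Then $\gamma+\phi'$ matches $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
In \textsc{Circulation}, try all three trees, all even subgraphs from Lemma~\ref{lem:mod2}, both signs, and all subgraphs $F$ given by a $k$-universal family. By the proof of Theorem~\ref{thm:sample}, every feasible unit pattern of size at most $k$ is matched by some outcome.

The number of outcomes is $2^{\Oh(k)}\ell^{\Oh(\log^2(k+1))}$. This is $2^{\Oh(k)}m^{o(1)}$, because
\[
\log^2(k+1)\cdot\log\ell\ \leq\ \log^4(k+1)+\log^2\ell .
\]
Use this list, with parameter $6d$, in the proof of Theorem~\ref{thm:main}. Instead of selecting paths at random, try all subfamilies of $\flow$ with at most $5d$ paths. There are at most $\binom{k+5d}{5d}=(2k/d)^{\Oh(d)}$ of them.
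\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $d=k-\lambda$, and take $\lambda$ complete binary trees with $d+1$ levels each. Join $s$ to every root by one edge, and join every leaf to $t$ by two parallel edges. The maximum flow value is $\lambda$.

Let $Y$ be a set of tree nodes that is closed under taking parents, and put $S_Y=\{s\}\cup Y$. Both $S_Y$ and its complement are connected, so $\delta(S_Y)$ is a minimal cut. Every tree node has one edge up and two edges down, so $|\delta(S_Y)|=\lambda+|Y|$.

Let $c(x)=1+xc(x)^2$ be the Catalan series. The number of sets $Y$ with $|Y|=d$ is
\[
[x^d]\,c(x)^\lambda=\frac{\lambda}{2d+\lambda}\binom{2d+\lambda}{d},
\]
which is the number in the statement.

Suppose that two distinct such sets $Y,Y'$ both give $(s,t)$-cuts of $G+A$. Then no edge of $A$ leaves $S_Y$ or $S_{Y'}$, so none leaves $S_{Y\cap Y'}$. Hence $G+A$ has an $(s,t)$-cut of size $\lambda+|Y\cap Y'|<k$, and neither of the two cuts is minimum.
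\end{proof}

Let $N$ be the number of these cuts, and let $B=\binom{2k-\lambda}{k-\lambda}$. The $N$ success events are disjoint, so one of them has probability at most $1/N$.

We claim that $N\geq\sqrt B$ for large $k$. If $\lambda=k$, then $N=B=1$. If $k/2\leq\lambda<k$, then $N\geq B/3$ and $B>k$. If $\lambda<k/2$, then $N\geq B/(2k)$ and $B\geq2^{k/2}$. This proves the claim, so the bound of Theorem~\ref{thm:main} is tight. Directing all edges away from $s$ gives the same lower bound for directed graphs.

\subsection{Bi-objective cuts}

\begin{proof}[Proof of Corollary~\ref{cor:bi}]
We may look for a solution that is a minimal cut. Run Theorem~\ref{thm:main} $2^{\Oh(k)}$ times, or use Theorem~\ref{thm:det}. For each output, give the edges of $A$ infinite weight. If the minimum cuts of $G+A$ have size at most $k$, find a lightest one, and accept if its weight is at most $W$. Any accepted cut is a solution, and we accept whenever a solution is captured.

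It remains to find a lightest minimum cut in time $2^{\Oh(k)}(n+m)$. We may assume that the graph is connected. Compute a maximum flow. The minimum cuts are the sets $\delta(Y)$ such that $s\in Y$, $t\notin Y$, and no residual arc leaves $Y$~\cite{PQ}. Contract the strong components of the residual graph. This absorbs all unused edges and leaves an acyclic union of at most $k$ flow paths.

In a topological order of this graph, at most $k$ edges leave any prefix. Dynamic programming along the order only has to remember which of these edges have their tail in $Y$, so it has at most $2^k$ states per position.

In directed graphs, use Theorem~\ref{thm:dir-intro}. As in~\cite{I}, finish with one minimum cut computation in which every arc of $G$ has capacity $M$ plus its weight, for $M$ larger than the total weight.
\end{proof}

\section{Directed flow-augmentation}

\paragraph{Star cuts and safe arcs.}
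We follow the conventions of~\cite{I}. Arcs have capacity $1$ or $\infty$, cuts consist of unit arcs, and the arcs of $A$ have infinite capacity. A \emph{flow} is a family of simple $(s,t)$-paths that uses no unit arc twice.

For an $(s,t)$-cut $Z$, let $S$ be the set of vertices reachable from $s$ in $G-Z$, and let $T$ be the set of vertices that can reach $t$ in $G-Z$. The cut is a \emph{star cut} if $Z$ is exactly the set of arcs leaving $S$. Its \emph{core}, $\core(Z)\subseteq Z$, is the set of arcs entering $T$. A minimal cut is a star cut that equals its core.

Call an arc \emph{safe} if its head is in $S$ or its tail is in $T$. A safe arc neither leaves $S$ nor enters $T$. So adding safe arcs changes none of $S$, $T$, and $\core(Z)$.

\begin{theorem}\label{thm:dir}
Given a directed graph $G$, vertices $s,t$, and a positive integer $k\geq\lambda$, one can sample in time $k^{\Oh(1)}(n+m)$ a pair $(A,\wflow)$ with the following property. For every star cut $Z$ of size at most $k$, with probability $k^{-\Oh(k-\lambda)}$,
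\begin{itemize}
\item all arcs of $A$ are safe, and
\item $\wflow$ is a flow of $|\core(Z)|$ paths in $G+A$, each containing exactly one arc of $Z$.
\end{itemize}
Alternatively, one can deterministically list $(k\log n)^{\Oh(k-\lambda)}$ pairs, in polynomial time per pair, such that for every such $Z$ one of them has these two properties.
\end{theorem}

On success, $\core(Z)$ is a minimum cut of $G+A$, so Theorem~\ref{thm:dir-intro} follows. If $\lambda\in\{0,k\}$, then $A=\emptyset$ and any maximum flow will do. We therefore assume that $\lambda\geq1$ and $d=k-\lambda\geq1$. For the analysis we fix $Z$, $S$, and $T$.

\subsection{Layers and the algorithm}

The algorithm maintains a set $A$, a maximum flow $\flow$ of $G+A$ with residual graph $H$, and two lists $\mathcal U,\mathcal W$ of vertex sequences.

For $U=(u_1,\dots,u_r)\in\mathcal U$, let $X_i$ be the set of vertices reachable in $H$ from $\{u_1,\dots,u_i\}$, with $X_0=\emptyset$. The \emph{layers} of $U$ are the sets $L_i=X_i\setminus X_{i-1}$ for $1\leq i\leq r$, together with $L_{r+1}=V\setminus X_r$. They can be computed by one incremental search.

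Since $H$ contains the reverse of every arc of a path $P\in\flow$, each $X_i$ meets $P$ in a prefix. Thus the layers cut $P$ into consecutive subpaths, which we call the \emph{segments} of $P$. The algorithm is shown in Figure~\ref{fig:dir}.

\begin{figure}[ht]
\small
Put $\rho=1/(2k+1)$. Choices of $U\in\mathcal U$, $W\in\mathcal W$, and $P\in\flow$ are uniform, and all coins are independent.
\begin{description}
\item[\textsc{Extend}.] Choose $U$ and $P$. Keep each segment of $P$ with probability $\rho$. Add the concatenation of the kept segments to $\mathcal U$ as a new sequence.
\item[\textsc{Co-extend}.] Do the same with all arcs and paths reversed, and with $\mathcal W$ in place of $\mathcal U$.
\item[\textsc{Augment}.] Choose $U$ and $W$. Let $y(i)$ be the first vertex of $W$ that lies in $X_i$, if there is one. Let $i_1<\dots<i_h$ be the indices at which $y(i)$ becomes defined or changes. Put $x_j=u_{i_j}$ and $y_j=y(i_j)$. If $h\geq1$, add the arcs
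\[
(s,x_1),\ (y_1,x_2),\ \dots,\ (y_{h-1},x_h),\ (y_h,t)
\]
to $A$, and recompute $\flow$. If the flow value exceeds $k$, stop with an arbitrary output.
\item[\textsc{Shortcut}$(P)$.] Choose $U$. Keep each arc of $P$ that joins two consecutive segments with probability $\rho$. Replace $P$ by the $(s,t)$-path that traverses the kept arcs in order, bridging each gap by a new arc of $A$.
\end{description}
\noindent\textbf{Algorithm} \textsc{Directed}$(G,s,t,k)$
\begin{enumerate}
\item Let $A=\emptyset$, and compute $\flow$. Let $\mathcal U$ consist of the vertex sequences of its paths, and $\mathcal W$ of their reversals.
\item Repeat at most $3d$ times: with probability $1/4$ each, \textsc{Extend}, \textsc{Co-extend}, \textsc{Augment}, or leave the loop.
\item Apply \textsc{Shortcut} to each path of $\flow$ with probability $\rho$, always using the graph $H$ from the end of the loop. Return $A$ and the resulting paths.
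\end{enumerate}
\caption{The algorithm for directed graphs.}\label{fig:dir}
\end{figure}

Both lists have at most $\lambda+3d\leq3k$ members. When items are kept with probability $\rho$, a given item is kept and at most $2k$ other given items are dropped with probability at least $\rho(1-\rho)^{2k}\geq\rho/e$.

For $U\in\mathcal U$, let $a=a(U)$ be the length of the longest prefix of $U$ contained in $S$.

\begin{lemma}\label{lem:layers}
Every vertex of $L_i$, for $i\leq r$, is reachable from $u_i$ by a path of $H$ inside $L_i$. If all arcs of $A$ are safe, then at most $k$ of the layers $L_1,\dots,L_a$ contain a vertex outside $S$.
\end{lemma}
\begin{proof}
No arc of $H$ leaves $X_{i-1}$. So a path from $u_i$ to a vertex of $L_i$ avoids $X_{i-1}$, and hence stays in $L_i$.

If $i\leq a$ and $L_i\not\subseteq S$, then such a path contains an arc of $H$ that leaves $S$ and has both ends in $L_i$. The total residual capacity of the arcs leaving $S$ is $|Z|-|\flow|\leq k$.
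\end{proof}

\subsection{Correctness of the loop}

Let $S_0$ be the union, over $U\in\mathcal U$, of the longest prefix of $U$ inside $S$. Define $T_0$ in the same way from $\mathcal W$ and $T$. Let $\widehat S$ be the set of vertices reachable from $S_0$ in $H$, and let $\widehat T$ be the set of vertices that can reach $T_0$ in $H$. We use the potential
\[
\Phi=|\flow|+\bigl|\{(u,v)\in Z:u\in S_0\}\bigr|+\bigl|\{(u,v)\in\core(Z):v\in T_0\}\bigr| .
\]
Initially $\Phi\geq3\lambda$, since each path of $\flow$ contributes its first arc leaving $S$ and its last arc entering $T$. No term ever decreases, and $\Phi\leq3k$ as long as all arcs of $A$ are safe.

Call the state \emph{final} if $|\flow|=|\core(Z)|$ and $S\subseteq\widehat S$.

\begin{lemma}\label{lem:progress}
Suppose that all arcs of $A$ are safe and the state is not final. Then, with probability $k^{-\Oh(1)}$, the next iteration adds only safe arcs and increases $\Phi$.
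\end{lemma}
\begin{proof}
\emph{Case 1: $S\not\subseteq\widehat S$.}
We have $s\in S_0$, and all of $S$ is reachable from $s$ in $G[S]$. So $G[S]$ has an arc $(x,y)$ with $x\in\widehat S$ and $y\notin\widehat S$. This arc is not in $H$, so it lies on some $P\in\flow$. Since $\widehat S$ meets $P$ in a prefix, that prefix ends at $x$.

Follow $P$ from $y$ to the first arc that leaves $S$, and let $z$ be its tail. This arc belongs to $Z$. Moreover $z\notin\widehat S$, and in particular $z\notin S_0$.

There is $U\in\mathcal U$ with $x\in X_a$. As $X_a\subseteq\widehat S$, the prefix of $P$ in $X_a$ also ends at $x$. Hence every vertex outside $S$ that precedes $z$ on $P$ lies in $X_a$. By Lemma~\ref{lem:layers}, these vertices occupy at most $k$ segments, and none of those segments contains $z$.

With probability $k^{-\Oh(1)}$, we call \textsc{Extend} on $U$ and $P$, drop these segments, and keep the segment of $z$. Then $z$ joins $S_0$, and $\Phi$ increases.

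\emph{Case 2: $T\not\subseteq\widehat T$.}
Apply the argument of Case~1 to \textsc{Co-extend} in the reversed graph, with $T$ and $\core(Z)$ in place of $S$ and $Z$.

\emph{Case 3: $S\subseteq\widehat S$ and $T\subseteq\widehat T$.}
Since the state is not final, $|\flow|<|\core(Z)|$. We claim that $H$ has a path from $S$ to $T$. An unused arc of the core is such a path. If all arcs of the core are used, then some $P\in\flow$ contains two of them. In that case, walk backwards along $P$ from the tail of the later one to the head of the earlier one.

It follows that $H$ has a path from $S_0$ to $T_0$. So there are $U$ and $W$ such that $X_a$ meets the longest prefix of $W$ inside $T$. With probability $k^{-\Oh(1)}$, we call \textsc{Augment} on this pair.

Let $b$ be the largest index with $i_b\leq a$. Then $x_1,\dots,x_b\in S$. The vertex $y_b=y(a)$ lies in the longest prefix of $W$ inside $T$, and $y_{b+1},\dots,y_h$ come even earlier in $W$. Hence $y_b,\dots,y_h\in T$. Every added arc has its head among $x_1,\dots,x_b$ or its tail among $y_b,\dots,y_h$, so it is safe.

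Finally, $y_j\in L_{i_j}$, so $H$ has a path from $x_j$ to $y_j$ for every $j$. The new arcs join these paths into an augmenting walk, and $|\flow|$ increases.
\end{proof}

\subsection{The witnessing flow and final proof}

\begin{lemma}\label{lem:shortcut}
Suppose that all arcs of $A$ are safe and the state is final, and let $P\in\flow$. With probability $k^{-\Oh(1)}$, \textsc{Shortcut}$(P)$ adds only safe arcs and produces a path with exactly one arc of $Z$.
\end{lemma}
\begin{proof}
The core is a minimum cut. Hence no arc of $H$ enters $T$, and $P$ enters $T$ by a single arc $e=(z,z')$ and never leaves it. Since $z\in S\subseteq\widehat S$, some $U\in\mathcal U$ has $z\in X_a$. As $X_a\cap T=\emptyset$, the arc $e$ joins two consecutive segments.

Consider the earlier arcs of $P$ that join two segments. Their tails lie in distinct layers among $L_1,\dots,L_a$. By Lemma~\ref{lem:layers}, at most $k$ of them have their tail outside $S$. At most $k$ of them belong to $Z$. With probability $k^{-\Oh(1)}$, we choose $U$, drop all these arcs, and keep $e$.

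Then the new arcs before $e$ have their heads in $S$, and the new arcs after $e$ have their tails in $T$. So all new arcs are safe. The kept arcs before $e$ avoid $Z$ by our choice, and those after $e$ avoid $Z$ because they lie inside $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
The potential starts at $3\lambda$ or more and can increase at most $3d$ times while $A$ is safe. By Lemma~\ref{lem:progress}, with probability $k^{-\Oh(d)}$ the loop reaches a final state with only safe arcs and ends there.

Every path of $\flow$ then contains exactly one arc of the core. At most $|Z|-|\core(Z)|\leq d$ paths contain another arc of $Z$. With probability at least $\rho^d(1-\rho)^k$, we apply \textsc{Shortcut} to exactly these paths. By Lemma~\ref{lem:shortcut}, all these calls succeed with probability $k^{-\Oh(d)}$. A replacement path uses no unit arc outside the path it replaces, so the result is a flow with the required properties.

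There are $\Oh(k)$ operations. Each adds $\Oh(n)$ arcs and needs $\Oh(k)$ graph searches. This gives the running time.

For the deterministic version, branch over all choices of operations, sequences, and paths, and over all sets of at most $d$ paths to shortcut. Each remaining random subset has to contain one given item from a list of at most $n$ items and avoid at most $2k$ others. The product of the differences between their indices and the index of the given item has at most $2k\log_2n$ prime divisors. So a residue class modulo one of the first $\lfloor2k\log_2n\rfloor+1$ primes is a suitable subset. Trying all these classes gives $(k\log n)^{\Oh(1)}$ branches for each of the $\Oh(d)$ operations.
\end{proof}

\end{document}
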